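# Linear codes beat the Gilbert–Varshamov bound over all but finitely many finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Algebraic geometry codes are known to beat the asymptotic Gilbert–Varshamov bound over all large finite fields that are not prime. We prove that they also beat it over all large prime fields. Over each such field we give a deterministic polynomial-time construction for every large length, and we show that block-transitive codes beat the bound as well. The proof constructs tame Galois towers showing that Ihara's constant satisfies $A(q)\ge(4/e-o(1))\log_2 q$. The threshold for beating the Gilbert–Varshamov bound is $(1+o(1))\log_2 q$.

## 1. Introduction

Throughout, $\log=\log_2$ and $h$ is the binary entropy function. Let $\alpha_q^{\rm lin}(\delta)$ be the largest asymptotic rate of linear codes over $\mathbb F_q$ with relative distance at least $\delta$. For $0<\delta<1-1/q$, the Gilbert–Varshamov (GV) bound is

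$$\alpha_q^{\rm lin}(\delta)\ \ge\ R_{\rm GV}(q,\delta):=1-\delta-\frac{h(\delta)+\delta\log(1-1/q)}{\log q}.\tag{1}$$

Let $N_q(g)$ be the largest number of rational places of a function field of genus $g$ over $\mathbb F_q$. Ihara's constant is $A(q)=\limsup_{g\to\infty}N_q(g)/g$. Algebraic geometry (AG) codes give the Tsfasman–Vlăduţ–Zink bound [TVZ]:

$$\alpha_q^{\rm lin}(\delta)\ \ge\ 1-\delta-\frac1{A(q)}.\tag{2}$$

To improve on (1) by means of (2), one therefore needs $A(q)>\log q$.

### Previous results

**Non-prime fields.** For square $q$, Ihara [Ih] and Tsfasman–Vlăduţ–Zink [TVZ] showed that $A(q)\ge\sqrt q-1$. Bassa, Beelen, Garcia and Stichtenoth [BBGS] treated the other non-prime fields. Together these results give

$$A(q)\ge q^{1/3}-1\qquad(q\text{ not prime}).\tag{3}$$

Their precise forms show that linear codes beat GV for every non-prime $q\ge49$, except possibly $q=125$.

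**Prime fields.** Serre [Se] proved $A(q)\ge c\log q$ for all $q$ using class field towers. The constant recorded in the literature is $c=1/96$ [NX, Theorem 5.2.9]. Better bounds are known for particular small primes, but they remain well below $\log p$; see the survey [Be]. To my knowledge, there was no prime $p$ for which linear codes over $\mathbb F_p$ were known to exceed the rate (1).

**Other improvements of GV.** Over all large alphabets, GV can be beaten by nonlinear codes [Li]. Another line of work improves the GV bound on the number of codewords by factors polynomial in the length [JV, GZ, X1], which leaves the asymptotic rate unchanged. I have not been able to consult the very recent preprint [X2] and make no comparison with it.

**Codes with symmetry.** Over square fields, (2) is attained by transitive codes [St2] and by block-transitive codes [CPT]. A code is *$s$-block-transitive* if its coordinates form $s$ blocks of equal size and some group of permutation automorphisms preserves each block and is transitive on it. Chara, Podestá and Toledano [CPT] also construct such codes over prime fields. Their class field towers guarantee a rate $\ell-\delta$ with $\ell<3/4$, and their subfield subcodes guarantee a rate below $1-2\delta$.

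### New results

**Theorem 1.** We have
$$\liminf_{q\to\infty}\frac{A(q)}{\log q}\ \ge\ \frac4e=1.4715\ldots$$
Moreover, $A(q)>1.006\log q$ for every prime power $q\ge 2^{3000}$.

This crosses the threshold, and gives the main result.

**Theorem 2.** Over every finite field with $q\ge2^{3000}$ elements, prime or not,
$$\alpha_q^{\rm lin}(1/2)>R_{\rm GV}(q,1/2).$$
For all sufficiently large $q$, we have $\alpha_q^{\rm lin}(\delta)>R_{\rm GV}(q,\delta)$ for every $\delta\in[0.18,\,0.82]$.

The codes can be constructed efficiently, and they can be chosen with symmetry.

**Theorem 3.** Let $0<c<4/e$, and let $q$ be an odd prime power that is sufficiently large in terms of $c$. Put $\gamma=1/(c\log q)$.

**(a)** For every sufficiently large $n$ and every $1\le k\le n$, there is a linear $[n,k]$ code over $\mathbb F_q$ with minimum distance at least $n-k+1-\gamma n$.

**(b)** There is an integer $s$ such that, for every $0<\delta<1-\gamma$, there are arbitrarily long $s$-block-transitive AG codes over $\mathbb F_q$ with relative distance at least $\delta$ and rate at least $1-\delta-\gamma$.

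**(c)** For fixed $q$ and $c$, generator matrices of codes as in (a) and (b) can be computed deterministically in time polynomial in the length.

### The method

We consider $2$-extensions of $\mathbb F_q(x)$ ramified at $d+1$ rational places, each with index $2$. Forcing a further rational place to split adds one relation to the Galois group. The deeper these relations lie in the Zassenhaus filtration, the more of them can be added while the group stays infinite. At depth $r+1$ we can add about $d^{r+1}/(er)$.

To find such places we apply the pigeonhole principle to their Frobenius elements, modulo a subgroup of index about $2^{d^r/r}$. This gives many places whose Frobenius elements agree to high depth. We then kill one of these elements. That costs only $d$ relations of depth $2$, and it makes all the other Frobenius elements deep.

Cutting a Galois group by deep Frobenius elements and by powers of inertia generators is a technique of Hajir, Maire and Ramakrishna [HMR]. Deep relations were also used for $A(2)$ and $A(3)$ by Kuhnt and by Duursma and Mak; see [DM]. Our case $r=1$ is a variant of Serre's construction, which uses points with the same quadratic characters. That case gives the constant $1$, exactly the threshold.

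The new ingredient is the pigeonhole argument in nonabelian quotients. It works for quotients of order $q^{1-o(1)}$. The effective Chebotarev theorem reaches only order $q^{1/2-o(1)}$, which would give the insufficient constant $2/e$.

## 2. Tools

### Pro-2 groups

Subgroups of profinite groups are understood to be closed. Let
$$\Delta=\langle\tau_0,\tau_1,\dots,\tau_d\mid\tau_0\tau_1\cdots\tau_d=1\rangle$$
in the category of pro-$2$ groups. It is free on $\tau_1,\dots,\tau_d$.

Let $I$ be the augmentation ideal of $\mathbb F_2[[\Delta]]$. The *Zassenhaus filtration* is $D_j=\{w\in\Delta: w-1\in I^j\}$. The $D_j$ are open normal subgroups with $[D_i,D_j]\subseteq D_{i+j}$. The group $D_2$ is the Frattini subgroup, so $\Delta/D_2\cong\mathbb F_2^d$.

We use two classical results.

**Golod–Shafarevich–Vinberg theorem** ([Vi]; see [HMR, §1.2]). *Let $\rho_i\in D_{e_i}$ be finitely many elements, with all $e_i\ge2$. Suppose that $1-dt+\sum_i t^{e_i}\le0$ for some $t\in(0,1)$. Then the quotient of $\Delta$ by the normal subgroup generated by the $\rho_i$ is infinite.*

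**Jennings–Lazard formula** (see [MRT]). *The numbers $c_j=\log[D_j:D_{j+1}]$ satisfy*
$$\prod_{j\ge1}(1+t^j)^{c_j}=\frac1{1-dt}.\tag{4}$$

Let $N$ be the normal subgroup of $\Delta$ generated by $\tau_0^2,\dots,\tau_d^2$. For $r\ge1$ put
$$b(d,r)=\log\,[\Delta:D_{r+1}N].$$

**Lemma 4.** We have $b(d,r)\ge d$ and $b(d,2)\le d(d+1)/2$. For fixed $r\ge2$,
$$b(d,r)\le d^r/r+O_r(d^{r-1}).$$

*Proof.* The first bound holds because $D_{r+1}N\subseteq D_2$.

The group $\Delta/D_3N$ has nilpotency class at most $2$ and is generated by $d$ involutions. Their $\binom d2$ commutators are central and have order at most $2$. So the group has order at most $2^{d+\binom d2}$.

Taking formal logarithms in (4) and comparing coefficients gives
$$\sum_{j\mid n}(-1)^{n/j-1}jc_j=d^n.$$
By induction, $nc_n=d^n+O_n(d^{n/2})$. The last bound now follows from $b(d,r)\le c_1+\dots+c_r$. ∎

### The punctured line

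**Grothendieck's theorem** [SGA1, Exposé XIII, Corollaire 2.12]. *Let $\Bbbk$ be an algebraically closed field of characteristic different from $2$, and let $P_0,\dots,P_d$ be distinct places of $\Bbbk(x)$. The Galois group of the maximal pro-$2$ extension of $\Bbbk(x)$ unramified outside these places is isomorphic to $\Delta$. The isomorphism can be chosen so that $\tau_i$ generates an inertia group above $P_i$.*

### AG codes

Let $F/\mathbb F_q$ be a function field of genus $g$ with distinct rational places $Q_1,\dots,Q_n$. Let $Z$ be a divisor of degree less than $n$ whose support avoids them. Evaluating the Riemann–Roch space $\mathcal L(Z)$ at the $Q_i$ gives a linear code with

$$\text{dimension}\ \ge\deg Z+1-g,\qquad\text{minimum distance}\ \ge n-\deg Z.\tag{5}$$

See [St1, §2.2].

## 3. The towers

Let $q$ be odd and $K=\mathbb F_q(x)$. We identify $a\in\mathbb F_q$ with the place $x=a$ of $K$.

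**Proposition 5.** Let $d\ge4$ and $r,s\ge1$ be integers such that
$$1-dt+(2d+1)t^2+st^{r+1}\le0\quad\text{for some }t\in(0,1).\tag{6}$$
Let $B\subseteq\mathbb F_q$ satisfy
$$|B|\ge s\,2^{b(d,r)}.\tag{7}$$
Let $S=\{P_0,\dots,P_d\}$ be any set of $d+1$ rational places of $K$ with $P_0=\infty$.

Then there are a set $T\subseteq B\setminus S$ with $|T|=s$ and Galois extensions $F_d\subset F_{d+1}\subset\cdots$ of $K$, with $[F_j:K]=2^j$, such that:

1. $F_j/K$ is unramified outside $S$ and has ramification index $2$ at each place of $S$;
2. every place of $T$ splits completely in $F_j$.

Each $F_j$ has full constant field $\mathbb F_q$, at least $s2^j$ rational places, and genus
$$g(F_j)=1+2^j(d-3)/4.\tag{8}$$
In particular, $A(q)\ge 4s/(d-3)$.

*Proof.* **Step 1: the arithmetic Galois group.** Put $\bar K=\overline{\mathbb F}_q(x)$. Let $M$ be the maximal pro-$2$ extension of $\bar K$ unramified outside $S$, and identify $\operatorname{Gal}(M/\bar K)$ with $\Delta$ by Grothendieck's theorem.

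Since $S$ is defined over $\mathbb F_q$ and $M$ is maximal, $M/K$ is Galois. Writing $\Pi=\operatorname{Gal}(M/K)$, we have an exact sequence
$$1\to\Delta\to\Pi\to\operatorname{Gal}(\overline{\mathbb F}_q/\mathbb F_q)=\widehat{\mathbb Z}\to1.$$

The extension $\bar K/K$ is unramified, so the inertia groups of $M/K$ are those of $M/\bar K$. Since $P_i$ is rational, only one place of $\bar K$ lies above it. Hence all inertia groups above $P_i$ are conjugate under $\Delta$.

For any $\varphi\in\Pi$ we can therefore write $\varphi\tau_i\varphi^{-1}=w\tau_i^uw^{-1}$, with $w\in\Delta$ and $u\in\mathbb Z_2^\times$. As $u$ is odd and $\Delta/D_2$ is elementary abelian,
$$\varphi\tau_i\varphi^{-1}\tau_i^{-1}\in D_2.\tag{9}$$

**Step 2: choosing the places.** For each $P\in B\setminus S$, choose a place of $M$ above $P$. It is unramified over $K$. Let $\varphi_P\in\Pi$ be its Frobenius element, which generates its decomposition group.

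Since $P$ is rational, $\varphi_P$ maps to $1\in\widehat{\mathbb Z}$. Thus all the $\varphi_P$ lie in a single coset of $\Delta$. This coset is a union of $2^b$ right cosets of $D_{r+1}N$, where $b=b(d,r)$. By (7) and the inequality $2^b\ge2^d>d$,
$$|B\setminus S|\ge s2^b-d>(s-1)2^b.$$
So there is a set $T$ of $s$ places whose Frobenius elements lie in the same right coset.

Fix $P_*\in T$ and put $\varphi=\varphi_{P_*}$. For $P\in T\setminus\{P_*\}$, write
$$\varphi_P=\rho_P\,n_P\,\varphi,\qquad\rho_P\in D_{r+1},\quad n_P\in N.\tag{10}$$

**Step 3: an infinite quotient.** Let $\pi:\Delta\to\Gamma$ be the quotient by the normal subgroup generated by:

- the $d+1$ elements $\tau_i^2$, for $0\le i\le d$;
- the $d$ elements $\varphi\tau_i\varphi^{-1}\tau_i^{-1}$, for $1\le i\le d$;
- the $s-1$ elements $\rho_P$.

The first two families lie in $D_2$, using (9) for the second. The third lies in $D_{r+1}$. By (6) and the Golod–Shafarevich–Vinberg theorem, $\Gamma$ is infinite.

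All the relations lie in $D_2$, so $\Gamma$ still surjects onto $\Delta/D_2=\mathbb F_2^d$. Every $\tau_i$, including $\tau_0$, is nontrivial in this quotient.

**Step 4: descent to $\mathbb F_q$.** Let $C\subseteq\Pi$ be the subgroup generated by $\varphi$. The surjection $\widehat{\mathbb Z}\to C$ sending $1$ to $\varphi$ is a section of $\Pi\to\widehat{\mathbb Z}$. Hence $\Pi=\Delta\rtimes C$.

By the second family of relations, the homomorphisms $w\mapsto\pi(\varphi w\varphi^{-1})$ and $w\mapsto\pi(w)$ agree on $\tau_1,\dots,\tau_d$. They therefore agree on $\Delta$. By continuity, $\pi(zwz^{-1})=\pi(w)$ for all $z\in C$ and $w\in\Delta$.

It follows that $\pi$ extends to a continuous surjective homomorphism
$$\pi:\Pi\to\Gamma,\qquad\pi(wz)=\pi(w)\quad(w\in\Delta,\ z\in C).$$
We have $\pi(\varphi)=1$, and then (10) gives $\pi(\varphi_P)=1$ for every $P\in T$.

Let $L$ be the fixed field of the kernel. Then $\operatorname{Gal}(L/K)=\Gamma$. The extension $L/K$ is unramified outside $S$, its inertia groups above $S$ have order $2$, and every place of $T$ splits completely.

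**Step 5: the finite layers.** Since $\Gamma$ is an infinite pro-$2$ group, it has a chain of open normal subgroups $\Gamma_d\supset\Gamma_{d+1}\supset\cdots$ with $\Gamma_d=\pi(D_2)$ and $[\Gamma:\Gamma_j]=2^j$. Let $F_j$ be the fixed field of $\Gamma_j$. Properties 1 and 2 follow from Steps 3 and 4.

The $s2^j$ places above $T$ have residue field $\mathbb F_q$, so $\mathbb F_q$ is the full constant field. The ramification is tame, and the Hurwitz formula gives
$$2g(F_j)-2=2^j\Big(-2+\frac{d+1}2\Big).$$
This is (8). Letting $j\to\infty$ gives $A(q)\ge4s/(d-3)$. ∎

## 4. Proofs of Theorems 1 and 2

**Lemma 6.** Fix $0<c<4/e$ and $0<\theta\le1$. For all sufficiently large $q$, there are integers $d\ge4$, $r\ge2$ and $s\ge1$ satisfying (6) and
$$s\,2^{b(d,r)}\le\theta q,\qquad\frac{4s}{d+1}\ge c\log q.$$

*Proof.* Since $(r/(r+1))^{r+1}\to1/e$, we can fix $r\ge2$ and $0<\varepsilon<1$ with
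$$4(1-\varepsilon)\Big(\frac r{r+1}\Big)^{r+1}>c.$$
Put
$$d=\Big\lfloor\big((1-\varepsilon)\,r\log q\big)^{1/r}\Big\rfloor,\qquad t=\frac{r+1}{rd},\qquad s=\Big\lfloor t^{-r-1}\Big(\frac1r-(2d+1)t^2\Big)\Big\rfloor.$$

As $q\to\infty$, we have $d\to\infty$ and $d^r/r\sim(1-\varepsilon)\log q$. Since $1-dt=-1/r$, condition (6) holds for large $q$. Since $(2d+1)t^2\to0$,
$$s\sim\Big(\frac r{r+1}\Big)^{r+1}\frac{d^{r+1}}r.$$
Consequently
$$\frac{4s}{d+1}\sim4(1-\varepsilon)\Big(\frac r{r+1}\Big)^{r+1}\log q,$$
which exceeds $c\log q$ for large $q$.

Finally, $\log s=O(\log\log q)$. So Lemma 4 gives $s2^{b(d,r)}\le q^{1-\varepsilon+o(1)}$, which is at most $\theta q$ for large $q$. ∎

**Proof of Theorem 1.** For even $q$, both assertions follow from (3). Let $q$ be odd. The asymptotic assertion follows from Lemma 6 with $\theta=1$ and Proposition 5 with $B=\mathbb F_q$.

Now suppose $q\ge2^{3000}$. Let $d$ be the largest integer with $d(d+2)/2\le\log q$. Since $76\cdot78/2=2964$, we have $d\ge76$. By maximality, $\log q<(d+1)(d+3)/2$. Take
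$$r=2,\qquad t=\frac3{2d},\qquad s=\Big\lceil\frac4{27}d^2(d-10)\Big\rceil.$$

For this $t$, condition (6) reads
$$s\le\frac4{27}d^3-\frac23d(2d+1).$$
The right side exceeds $\frac4{27}d^2(d-10)$ by $(4d^2-18d)/27\ge1$, so (6) holds.

For $d\ge30$ we have $s\le d^3\le2^{d/2}$. By Lemma 4,
$$s\,2^{b(d,2)}\le2^{d(d+2)/2}\le q.$$
So (7) holds with $B=\mathbb F_q$.

For $d\ge24$ we have $d(d-10)\ge(d-3)(d-8)$. Proposition 5 therefore gives
$$A(q)\ge\frac{4s}{d-3}\ge\frac{16}{27}\,d(d-8).$$
Hence
$$\frac{A(q)}{\log q}>\frac{32}{27}\cdot\frac d{d+1}\cdot\frac{d-8}{d+3}\ge\frac{32}{27}\cdot\frac{76}{77}\cdot\frac{68}{79}=\frac{165376}{164241}>1.006.\qquad∎$$

**Proof of Theorem 2.** By (2) and the definition of $R_{\rm GV}$,
$$\big(\alpha_q^{\rm lin}(\delta)-R_{\rm GV}(q,\delta)\big)\log q\ \ge\ h(\delta)+\delta\log(1-1/q)-\frac{\log q}{A(q)}.$$

For $\delta=1/2$ and $q\ge2^{3000}$, the right side is at least
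$$1+\tfrac12\log(1-1/q)-\frac1{1.006}>0.005.$$

For $\delta\in[0.18,0.82]$ we have $h(\delta)\ge h(0.18)>0.68>e/4$. By Theorem 1, the right side is then positive for all large $q$, uniformly in $\delta$. ∎

## 5. All lengths, and block-transitive codes

**Proof of Theorem 3(a).** The degrees in one tower are powers of $2$. We fill the gaps between them with auxiliary extensions of bounded odd degree.

Choose $\eta>0$ and $c'$ with $(1+\eta)c<c'<4/e$. Put $J=\lceil2/\eta\rceil$ and $\theta=(2J+1)^{-(2J+1)}$. Assume $q>2J+1$, and take $d,r,s$ from Lemma 6 applied to $c'$ and $\theta$.

Let $\nu\le2J+1$ be an odd positive integer. Consider pairs $(f,a)$ such that $f\in\mathbb F_q[z]$ is monic of degree $\nu$, $a\in\mathbb F_q$, and $f-a$ has $\nu$ distinct roots in $\mathbb F_q$. There are $q\binom q\nu$ such pairs and $q^\nu$ choices of $f$. So for some $f$, the set $B_\nu$ of such values $a$ satisfies
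$$|B_\nu|\ge q^{1-\nu}\binom q\nu\ge q\,\nu^{-\nu}\ge\theta q.$$

Let $E_\nu=\mathbb F_q(z)$, where $f(z)=x$. This is a separable extension of $K$ of degree $\nu$, and every place of $B_\nu$ splits completely in it. Apply Proposition 5 with $B=B_\nu$, and put $F_{j,\nu}=F_jE_\nu$.

The degrees $\nu$ and $2^j$ are coprime, so $[F_{j,\nu}:K]=\nu2^j$. The places of $T$ split completely in both factors, and hence in the compositum. Thus $F_{j,\nu}$ has constant field $\mathbb F_q$ and at least $\nu s2^j$ rational places.

Castelnuovo's inequality [St1, Theorem 3.11.3] bounds the genus of a compositum of two subfields, of genera $g_1,g_2$ and indices $n_1,n_2$, by $n_1g_1+n_2g_2+(n_1-1)(n_2-1)$. Together with (8), it gives
$$g(F_{j,\nu})\le\nu g(F_j)+(\nu-1)(2^j-1)\le\nu2^j\,\frac{d+1}4\le\frac{\nu s2^j}{c'\log q}.\tag{11}$$

Given a large $n$, choose $j\ge d$ so that $y=(n+1)/(s2^j)$ lies in $[J,2J)$. Let $\nu$ be the least odd integer with $\nu\ge y$. Then $\nu\le2J+1$ and $\nu<y+2\le(1+\eta)y$.

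So $F_{j,\nu}$ has at least $n+1$ rational places. By (11), its genus $g$ satisfies
$$g\le\frac{(1+\eta)(n+1)}{c'\log q}\le\gamma n$$
for large $n$.

If $k>n-g$, the claimed distance bound is trivial. Otherwise, take a rational place $Q$ and apply (5) with $Z=(k+g-1)Q$ and $n$ other rational places. Any $k$-dimensional subcode has minimum distance at least $n-k+1-g$. ∎

**Proof of Theorem 3(b).** Take $d,r,s$ from Lemma 6 applied to $c$ and $\theta=1$, and take the tower of Proposition 5 with $B=\mathbb F_q$.

Let $Z_j$ be the sum of the places of $F_j$ above $\infty$. It is invariant under $G=\operatorname{Gal}(F_j/K)$. It has degree $2^{j-1}$, because the ramification index at $\infty$ is $2$.

Put $a=\lfloor2s(1-\delta)\rfloor$, and evaluate $\mathcal L(aZ_j)$ at the $n=s2^j$ places above $T$. By (5) and (8), the relative distance is at least $1-a/(2s)\ge\delta$, and the rate is at least
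$$\frac a{2s}-\frac{d-3}{4s}\ \ge\ 1-\delta-\frac{d-1}{4s}\ \ge\ 1-\delta-\gamma.$$

The group $G$ preserves $\mathcal L(aZ_j)$ and acts simply transitively on each of the $s$ fibres above $T$. Hence the code is $s$-block-transitive. ∎

If each fibre is labelled by $G$, then $G$ acts by the same permutation on every block. So these codes are also quasi-transitive in the terminology of [CPT].

## 6. Polynomial-time construction

We now prove Theorem 3(c). Fix $q$, and fix sets $S,T$ as in Proposition 5. Since $q$ is fixed, Berlekamp's algorithm factors polynomials over finite extensions of $\mathbb F_q$ in deterministic polynomial time. The following known algorithms are then deterministic and run in polynomial time.

- **Function field arithmetic** [Ch, He]; see also [Di]. In a given finite separable extension of $K$, one can compute the genus, the places above a given place, valuations, residue classes, principal divisors, Riemann–Roch spaces and a reduced integral basis. A divisor is measured by the degrees of its positive and negative parts.
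- **Splitting matrix algebras** [IKR]. Given structure constants of a $K$-algebra isomorphic to $M_m(K)$, one can compute an isomorphism with $M_m(K)$.

Call a finite Galois $2$-extension of $K$ *admissible* if it is unramified outside $S$, has ramification indices at most $2$, and is completely split at $T$.

A compositum of admissible extensions is admissible, by Abhyankar's lemma. By Proposition 5, every admissible $F$ therefore lies in a strictly larger admissible extension. In a finite $2$-group, every nontrivial normal subgroup has a subgroup of index $2$ that is normal in the whole group. Hence **every admissible $F$ has an admissible quadratic extension**. It suffices to find one efficiently at each step.

**Lemma 7.** Let $F/K$ be admissible, with ramification index $2$ at every place of $S$. Given a multiplication table of $F$ over $K$ and the matrices of the elements of $G=\operatorname{Gal}(F/K)$, one can compute an admissible quadratic extension of $F$, with its automorphisms over $K$, in deterministic polynomial time.

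*Proof.* Put $m=|G|$.

**Step 1: cocycles.** For each $P\in S$, choose a place of $F$ above $P$. Let $\iota_P\in G$ generate its inertia group, and let $\phi_P\in G$ be a Frobenius element at that place. These elements commute, since a normal subgroup of order $2$ is central.

Let $W$ be the $\mathbb F_2$-vector space of normalized $2$-cocycles $\kappa:G\times G\to\{\pm1\}$ satisfying
$$\kappa(\iota_P,\iota_P)=1,\qquad\kappa(\iota_P,\phi_P)=\kappa(\phi_P,\iota_P)\qquad(P\in S).\tag{12}$$
Let $G_\kappa$ be the central extension defined by $\kappa$. Condition (12) says that the lifts of $\iota_P$ to $G_\kappa$ are involutions and commute with the lifts of $\phi_P$. We compute a basis $\kappa_1,\dots,\kappa_l$ of $W$ by linear algebra; here $l\le m^2$.

We claim that each $\kappa\in W$ has trivial class in the Brauer group of $K$. By the Hasse principle, it is enough to show that each local homomorphism $\operatorname{Gal}(K_P^{\rm sep}/K_P)\to G$ lifts to $G_\kappa$.

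For $P\notin S$, the homomorphism factors through $\widehat{\mathbb Z}$, so it lifts. For $P\in S$, it factors through the tame Galois group. That group has generators $\iota,\phi$, mapping to $\iota_P,\phi_P$, with defining relation $\phi\iota\phi^{-1}=\iota^q$. Since $q$ is odd, (12) shows that lifts of $\iota_P$ and $\phi_P$ satisfy this relation. This proves the claim.

**Step 2: Kummer generators.** For each $i$, form the crossed product algebra $\bigoplus_{\sigma\in G}Fu_\sigma$, in which
$$u_\sigma y=\sigma(y)u_\sigma\quad(y\in F),\qquad u_\sigma u_{\sigma'}=\kappa_i(\sigma,\sigma')u_{\sigma\sigma'}.$$
By the claim, it is isomorphic to $M_m(K)$. Using [IKR], compute a module of $K$-dimension $m$.

This module has dimension one over $F$, so it equals $Fv$ for any nonzero vector $v$. Define $\beta_{i,\sigma}\in F^\times$ by $u_\sigma v=\beta_{i,\sigma}v$. Then
$$\beta_{i,\sigma}\,\sigma(\beta_{i,\sigma'})=\kappa_i(\sigma,\sigma')\,\beta_{i,\sigma\sigma'}.$$
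Thus $\sigma\mapsto\beta_{i,\sigma}^2$ is a $1$-cocycle. By Hilbert's Theorem 90, there is $f_i\in F^\times$ with $\sigma(f_i)=\beta_{i,\sigma}^2f_i$ for all $\sigma$. We find $f_i$ by linear algebra over $K$.

Let $\mathcal H$ be the list consisting of:

- the elements $f_1,\dots,f_l$;
- one nonsquare in $\mathbb F_q$;
- the monic irreducible polynomials whose places belong to $S$ or lie below a zero or pole of some $f_i$.

This list has polynomial size.

**Step 3: some subproduct of $\mathcal H$ works.** Let $F(\sqrt f)$ be an admissible quadratic extension. It is unramified over $F$, since $F/K$ already has index $2$ along $S$.

Write $\sigma(f)=\beta_\sigma^2f$, with $\beta_1=1$. The cocycle
$$\kappa(\sigma,\sigma')=\beta_\sigma\,\sigma(\beta_{\sigma'})/\beta_{\sigma\sigma'}$$
describes the central extension $\operatorname{Gal}(F(\sqrt f)/K)$. The inertia groups above $S$ in this group have order $2$ and are central in their decomposition groups. Hence $\kappa\in W$, say $\kappa=\prod_i\kappa_i^{e_i}$ with $e_i\in\{0,1\}$.

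The function $\sigma\mapsto\beta_\sigma/\prod_i\beta_{i,\sigma}^{e_i}$ is then a $1$-cocycle, so it equals $\sigma(y)/y$ for some $y\in F^\times$. It follows that
$$f=a\,y^2\prod_if_i^{e_i}\qquad\text{with }a\in K^\times.$$
All valuations of $f$ are even. So $a$ has even valuation at every finite place of $K$ not represented in $\mathcal H$. Therefore $f$ is, up to a square, a subproduct of $\mathcal H$.

**Step 4: finding it.** Require a subproduct $f$ of $\mathcal H$ to have even valuation at every place of $F$, and to be a square in the completion at every place above $T$. Since $q$ is odd, the second requirement depends only on valuations and leading coefficients. These are polynomially many $\mathbb F_2$-linear conditions on the exponent vector. Compute a basis of the solution space.

The solutions that are squares in $F$ form a subspace, which is proper by Step 3. So some basis vector gives a nonsquare.

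A solution $f$ is a square exactly when $\frac12\operatorname{div}(f)$ is principal. Indeed, in that case $f$ is a constant times a square, and the constant is a square by the condition at a rational place above $T$. We can thus find a nonsquare solution by Riemann–Roch computations.

For this $f$, the extension $F(\sqrt f)/F$ is unramified and is split above $T$. We also know elements $\beta_\sigma$ with $\sigma(f)=\beta_\sigma^2f$, namely products of the $\beta_{i,\sigma}$. So $F(\sqrt f)/K$ is Galois, with automorphisms given by $\sqrt f\mapsto\pm\beta_\sigma\sqrt f$. It is therefore admissible. ∎

**Proof of Theorem 3(c).** Start from the fixed field $F_d$ and apply Lemma 7 repeatedly. To keep the descriptions small, we pass to a reduced integral basis after each step.

For a field $F$ of degree $m$ over $K$, such a basis $\omega_1,\dots,\omega_m$ comes with integers $a_i\ge0$. Its defining property [He] is that, for every $a\ge0$,
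$$\{x^u\omega_i:\ 1\le i\le m,\ 0\le u\le a-a_i\}\quad\text{is a basis of }\mathcal L\big(a\,(x)_\infty\big).$$
The genus formula (8) holds for each field we construct. Together with Riemann–Roch, it gives
$$\sum_ia_i=g(F)+m-1=O(m).$$

Now $\omega_i\omega_{i'}\in\mathcal L((a_i+a_{i'})(x)_\infty)$ and $\sigma(\omega_i)\in\mathcal L(a_i(x)_\infty)$. So the entries of the multiplication table and of the automorphism matrices are polynomials of degree $O(m)$.

The input to each step therefore has size $O(m^4)$, regardless of the earlier steps. We obtain a field of degree $2^j$, with all the properties in Proposition 5, in time polynomial in $2^j$.

Section 5 uses only finitely many choices of $S$, $T$, $F_d$ and $E_\nu$. They depend only on $q$ and $c$, and are fixed data of the algorithm. What remains is to form a compositum of bounded relative degree, compute a Riemann–Roch space, and evaluate its basis at rational places. Each of these takes polynomial time. ∎

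## 7. What remains open

The threshold $2^{3000}$ has not been optimized. The argument does not decide whether linear codes beat GV over small prime fields, in particular over $\mathbb F_2$. It also leaves open whether $A(p)/\log p$ is unbounded as $p$ ranges over the primes, and whether the codes in Theorem 3(b) can be made transitive.
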